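\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\newtheorem{thh}{Theorem}[section]
\newtheorem{lem}[thh]{Lemma}
\newtheorem{cor}[thh]{Corollary}
\newtheorem{prop}[thh]{Proposition}

\newcommand{\dem}{\noindent{\em Proof: }}
\newcommand{\qed}{\begin{flushright}$\blacksquare$\end{flushright}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\pa}[2]{\langle #1,#2\rangle}

\title{On rational maps with simple spectrum \\ and their centralizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a dominant rational self-map of a projective variety of dimension $d$. We say that $f$ has simple
spectrum if its dynamical degrees form a strictly log-concave sequence. For a birational map of a surface, this
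means that $f$ is loxodromic. We show that the degree of every dominant rational map commuting with an iterate
of such an $f$ is at most a fixed multiple of its first dynamical degree. We deduce that the birational maps
commuting with an iterate of $f$ form an extension of $\ZZ^r$, with $r\leq d-1$, by a group of bounded degree.
This carries the description of centralizers of loxodromic maps, due to Cantat and to Blanc and Cantat, from
surfaces to all dimensions and all characteristics. As an application, we describe the centralizers of a family
of polynomial automorphisms in the Cremona group of rank 3.
\end{abstract}

\section{Introduction}

Let $X$ be a normal projective variety of dimension $d\geq 2$ over an algebraically closed field $k$ of any
characteristic, and let $H$ be a very ample divisor on $X$. The degrees and the dynamical degrees of a dominant
rational map $f:X\dashrightarrow X$ are the numbers:
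$$
\deg_p(f)=\big((f^*H)^p\cdot H^{d-p}\big), \qquad \lambda_p(f)=\lim_{n\to\infty}\deg_p(f^n)^{1/n}
\qquad (0\leq p\leq d)
$$
where intersections are computed on the graph of $f$. These limits exist, are invariant under birational
conjugation and are log-concave in $p$ (see \cite{DS2}, \cite{Da}, \cite{Tr}). We write $\deg$ for $\deg_1$.
Following Xie \cite{Xi}, consider the ratios $\mu_p(f)=\lambda_p(f)/\lambda_{p-1}(f)$, which do not increase
with $p$. We say that $f$ has {\em simple spectrum} if:
$$
\mu_1(f)>\mu_2(f)>\dots>\mu_d(f)
$$
A birational map of a surface has simple spectrum exactly when it is loxodromic, i.e.\ when $\lambda_1>1$. For a
birational map of a threefold, the condition reads $\lambda_1^2\neq\lambda_2$ and $\lambda_2^2\neq\lambda_1$.

Our subject is the centralizer problem, which asks for the maps that commute with $f$. Denote by $S(f)$ the monoid
of dominant rational maps that commute with $f^m$ for some $m\geq 1$, and set:
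$$
Z(f)=\{g\in\Bir(X)\;|\;g\circ f=f\circ g\}, \qquad Z_\infty(f)=S(f)\cap\Bir(X)
$$
Large centralizers come from number fields. The units of a totally real field of degree $d$ act on its ring of
integers, hence on the torus $\mathbb{G}_m^d$ by monomial maps. If $f$ is given by a unit, then the $\mu_p(f)$ are
the absolute values of the conjugates of this unit (see \cite{FW}, \cite{Li}), and one can choose them distinct. In
this case $Z_\infty(f)$ contains a free abelian group of rank $d-1$, together with all translations of finite order.
Our main result says that this picture is the general one.

\begin{thh} \label{main}
Let $f$ be a dominant rational self-map of $X$ with simple spectrum.
\begin{enumerate}
\item There exist morphisms of monoids $\chi_1,\dots,\chi_d:S(f)\to(\RR_{>0},\times)$, with $\chi_p(f)=\mu_p(f)$,
and a constant $C>0$ such that, for every $g\in S(f)$:
$$
\lambda_1(g)=\max_p\chi_p(g) \quad \mbox{and} \quad C^{-1}\lambda_1(g)\leq\deg(g)\leq C\lambda_1(g)
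$$
\item The set $N=\{g\in Z_\infty(f)\;|\;\lambda_1(g)=1\}$ is a normal subgroup of $Z_\infty(f)$ on which the
degree is bounded, and $Z_\infty(f)/N$ is a free abelian group of rank $r\leq d-1$.
\end{enumerate}
\end{thh}
The elements of $S(f)$ are not assumed to commute with one another, and $C$ does not depend on the iterate of $f$
with which $g$ commutes. The example above shows that the bound on $r$ is attained, and that $N$ may be infinite.
The hypothesis on the spectrum cannot be removed. To see this, let $h$ be a loxodromic monomial automorphism of
$T=\mathbb{G}_m^2$, and let $f=h\times h$ act on $T\times T$. Then $Z(f)$ contains a copy of $GL_2(\ZZ)$. In
particular it contains the map $(u,v)\mapsto(u,uv)$, whose first dynamical degree is 1 and whose iterates have
unbounded degrees.

For loxodromic maps of surfaces, the problem was solved by Lamy for automorphisms of the plane (see \cite{Lam}),
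and by Cantat and by Blanc and Cantat in general (see \cite{Ca1}, \cite{BC}): the centralizer is virtually cyclic.
Their proofs use the action of the group on a tree or on an infinite-dimensional hyperbolic space. In higher
dimension, the results we know of concern special classes of maps. Dinh and Sibony obtained the bound $d-1$ for
abelian groups of automorphisms of compact K\"ahler manifolds (see \cite{DS1}), and Bisi studied commuting regular
polynomial automorphisms (see \cite{Bi}). Lonjou and Urech considered birational maps that preserve no fibration and
are not pseudo-regularizable, which excludes automorphisms of affine varieties. They showed that each element of the
centralizer of such a map $f$ has a nonzero power in the group spanned by $f$ (see \cite{LU}). Recently, Y.~Zhang
proved that a general endomorphism of $\PP^d_\CC$ commutes only with its iterates (see \cite{Zh}).
Theorem \ref{main} makes no assumption on $X$, nor on the indeterminacy of $f$.

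We draw two consequences, which both concern the size of $N$. Recall that $f$ is {\em cohomologically hyperbolic}
if no $\mu_p(f)$ equals 1. A birational map $f$ is {\em primitive} if there is no field $k\subset L\subset k(X)$
with $f^*L=L$ and $0<\mathrm{trdeg}_kL<d$.

\begin{cor} \label{hyperbolic}
Assume that $f$ has simple spectrum and is cohomologically hyperbolic. Then only finitely many dominant rational
maps of each degree commute with $f$. The group $Z(f)$ is finitely generated, and has a free abelian subgroup of
finite index and of rank at most $d-1$.
\end{cor}

\begin{cor} \label{primitive}
Assume that $k=\CC$, and that $f$ is a primitive birational map with simple spectrum. Then one of the following holds:
\begin{itemize}
\item $Z_\infty(f)=Z(f^m)$ for some $m\geq1$, and this group has a subgroup of finite index isomorphic to $\ZZ^r$,
where $1\leq r\leq d-1$,
\item $X$ is birational to an algebraic torus or to an abelian variety, on which every element of $Z_\infty(f)$ acts
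as a group automorphism followed by a translation.
\end{itemize}
\end{cor}
Loxodromic maps of surfaces are cohomologically hyperbolic, so Corollary \ref{hyperbolic} contains the results on
surfaces quoted above. For the plane, the toric exception in Corollary \ref{primitive} appears in \cite{DP}. In the
last section, we apply Corollary \ref{hyperbolic} to some polynomial automorphisms of $k^3$.

The basic tool is a Ptolemy inequality for nef divisors. Inequalities of this type are studied by Baker, Huh,
Kummer and Lorscheid \cite{BHKL}, and have been applied to degree growth by Hu and Jiang \cite{HJ} and by Hu
\cite{Hu}. We use it to construct $d$ linear forms on nef classes, one for each $\mu_p(f)$, which are eigenvectors
for the whole of $S(f)$. The main point is that these forms control the degree of {\em every} nef class
(Proposition \ref{control}). For $d=2$, they are given by the two invariant classes of \cite{BFJ} and \cite{Ca1}.

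Two questions are left aside. First, we do not compute the rank $r$ of a given map. Second, we say nothing about
maps with a repeated $\mu_p$. One may ask whether $Z(f)$ is still finitely generated for all cohomologically
hyperbolic maps; our argument does not decide this.

\section{Estimates for mixed degrees}

This section determines, up to bounded factors, the intersection numbers of the pull-backs of $H$ by the iterates
of $f$. We first fix the language.

By a {\em nef class}, we mean the numerical class of a nef $\RR$-Cartier divisor on a normal projective variety
with a birational morphism onto $X$. Such a class is identified with its pull-backs to higher models. Finitely many
nef classes always live on a common model. So their intersection numbers $(A_1\cdots A_d)$ are well defined,
multilinear and nonnegative. We write $A\leq B$ if $B-A$ is pseudo-effective on some model. Intersection numbers of
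nef classes are nondecreasing in each factor. A dominant rational map $g$ induces an additive and nondecreasing map
$g^*$ on nef classes, with:
$$
(g\circ h)^*=h^*g^* \quad\mbox{and}\quad (g^*A_1\cdots g^*A_d)=\lambda_d(g)\,(A_1\cdots A_d)
$$
where $\lambda_d(g)=[k(X):g^*k(X)]$. A {\em big class} will mean a nef class $B$ with $(B^d)>0$.

We need two classical facts, both valid in any characteristic. The first is Siu's inequality (see \cite{Laz},
Theorem 2.2.15, and \cite{Cu}). If $A$ is nef and $B$ is big, then:
\begin{equation} \label{siu}
A\leq d\,\frac{(A\cdot B^{d-1})}{(B^d)}\,B
\end{equation}
Thus any two big classes are bounded by multiples of one another, and a product of $d$ big classes is positive.
The second is the Hodge index theorem, in the following form (see \cite{BH}, Theorem 4.6). Let $\Gamma$ be a product
of $d-2$ nef classes, and set:
$$
\pa{a}{b}=(a\cdot b\cdot\Gamma)
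$$
Then for any nef classes $a_1,\dots,a_s$, the matrix $(\pa{a_i}{a_j})$ has at most one positive eigenvalue. The next
three lemmas are known, and we recall their proofs because they are short.

\begin{lem} \label{ptolemy}
For any nef classes $a,b,u,w$, each of the following three numbers is at most the sum of the other two:
$$
\alpha=\sqrt{\pa{a}{b}\pa{u}{w}},\qquad \beta=\sqrt{\pa{a}{u}\pa{b}{w}},\qquad \gamma=\sqrt{\pa{a}{w}\pa{b}{u}}
$$
\end{lem}
\dem Replace the diagonal entries of the Gram matrix of $a,b,u,w$ by zero. This subtracts a positive semidefinite
matrix, so the new matrix still has at most one positive eigenvalue. Its trace is zero, hence either it vanishes
or it has exactly one positive eigenvalue. In both cases its determinant is $\leq 0$. This determinant is equal to:
$$
-(\alpha+\beta+\gamma)(-\alpha+\beta+\gamma)(\alpha-\beta+\gamma)(\alpha+\beta-\gamma)
$$
and it would be positive if one of $\alpha,\beta,\gamma$ exceeded the sum of the other two.
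\qed
The second lemma is a form of the reverse Khovanskii--Teissier inequality (see \cite{LX}, \cite{Da}).

\begin{lem} \label{reverse}
Let $U_1,\dots,U_i,W_1,\dots,W_j$ and $B$ be big classes, and let $\Delta$ be a product of $d-i-j$ big classes. Then:
$$
(U_1\cdots U_i\cdot W_1\cdots W_j\cdot\Delta)\,(B^{i+j}\cdot\Delta)\leq
4^{ij}\,(U_1\cdots U_i\cdot B^j\cdot\Delta)\,(B^i\cdot W_1\cdots W_j\cdot\Delta)
$$
\end{lem}
\dem Set $F(s,t)=(U_1\cdots U_s\cdot W_1\cdots W_t\cdot B^{i+j-s-t}\cdot\Delta)>0$. For $0\leq s<i$ and $0\leq t<j$,
Lemma \ref{ptolemy} applied to the classes $U_{s+1},W_{t+1},B,B$ gives:
$$
F(s+1,t+1)F(s,t)\leq 4\,F(s+1,t)F(s,t+1)
$$
The product of these $ij$ inequalities is $F(i,j)F(0,0)\leq 4^{ij}F(i,0)F(0,j)$.
\qed
{\em From now on, $f$ has simple spectrum. We write $\lambda_p$ and $\mu_p$ for $\lambda_p(f)$ and $\mu_p(f)$, and
$A_n=(f^n)^*A$ for any nef class $A$.} The notation $x\asymp y$ means that $x/y$ lies between two positive constants
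that do not depend on the orders of the iterates involved. For the next lemma, see \cite{BFJ} and \cite{DF} when
$p=1$, and \cite{Hu} in general.

\begin{lem} \label{pure}
For every $p$, the sequence $D_p(n)=(H_n^p\cdot H^{d-p})$ satisfies $D_p(n)\asymp\lambda_p^n$.
\end{lem}
\dem This is clear for $p=0$ and $p=d$. Assume that $0<p<d$ and $n\geq1$, and set:
$$
F(s,t)=(H_{n+1}^s\cdot H_n^{p-s}\cdot H_1^t\cdot H^{d-p-t})
$$
By (\ref{siu}), there is a constant $c$ with $c^{-1}H\leq H_1\leq cH$. Hence $c^{-1}H_n\leq H_{n+1}\leq cH_n$, and
$F(s,t)\asymp D_p(n)$. For $0\leq s<p$ and $0\leq t<d-p$, apply Lemma \ref{ptolemy} to $H_{n+1},H_n,H_1,H$, with
$\Gamma=H_{n+1}^s\cdot H_n^{p-s-1}\cdot H_1^t\cdot H^{d-p-t-1}$. We get:
$$
\Big|\sqrt{F(s+1,t)F(s,t+1)}-\sqrt{F(s,t)F(s+1,t+1)}\Big|=O\Big(\sqrt{D_{p+1}(n)D_{p-1}(n)}\Big)
$$
Since $\lambda_{p+1}\lambda_{p-1}<\lambda_p^2$, the quotient of the two terms on the left is $1+O(\theta^n)$ for some
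$\theta<1$. We square these quotients and multiply them over all $(s,t)$. Since $F(0,d-p)=\lambda_dD_p(n-1)$ and
$F(p,d-p)=\lambda_dD_p(n)$, this yields:
$$
\frac{D_p(n+1)D_p(n-1)}{D_p(n)^2}=\frac{F(p,0)F(0,d-p)}{F(0,0)F(p,d-p)}=1+O(\theta^n)
$$
So $D_p(n+1)/D_p(n)$ tends to a positive limit with an error $O(\theta^n)$. This limit can only be $\lambda_p$.
Therefore $D_p(n)/\lambda_p^n$ has a positive limit.
\qed
Given an unordered family $I=(n_1,\dots,n_d)$ of nonnegative integers, set:
$$
M(I)=\prod_{t\geq0}\lambda_{\#\{i\,|\,n_i>t\}}
$$
where $t$ runs over the integers. If $n_1\geq\dots\geq n_d$, then $M(I)=\mu_1^{n_1}\cdots\mu_d^{n_d}$. Denote by
$b^{[i]}$ the family made of $i$ copies of an integer $b$. Let $P$ be a family of $i$ integers $\geq b$, let $Q$ be a
family of $j$ integers $\leq b$, and let $J$ be any family of $d-i-j$ integers. Then:
\begin{equation} \label{model}
M(J,P,Q)\,M(J,b^{[i+j]})=M(J,P,b^{[j]})\,M(J,b^{[i]},Q)
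\end{equation}
Indeed, let $x,y,z$ be the numbers of entries $>t$ in $J,P,Q$. On each side, the factor of index $t$ is
$\lambda_{x+y}\lambda_x$ if $t\geq b$, and $\lambda_{x+i+z}\lambda_{x+i+j}$ if $t<b$.

The exponential growth rates of mixed degrees are studied in \cite{Xi}. We need an estimate without any
subexponential loss.

\begin{prop} \label{mixed}
We have $(H_{n_1}\cdots H_{n_d})\asymp M(n_1,\dots,n_d)$, uniformly in $n_1,\dots,n_d\geq0$.
\end{prop}
\dem Let $\rho(I)$ be the quotient of the left side by the right side. We argue by induction on the number of
distinct entries of $I$. If $I=(a^{[p]},b^{[d-p]})$ with $a\geq b$, then $\rho(I)=D_p(a-b)/\lambda_p^{a-b}$, and
Lemma \ref{pure} applies.

By Lemma \ref{reverse} and (\ref{model}), for all $J,P,Q,b$ as above we have:
\begin{equation} \label{rho}
\rho(J,P,Q)\,\rho(J,b^{[i+j]})\leq 4^{d^2}\rho(J,P,b^{[j]})\,\rho(J,b^{[i]},Q)
\end{equation}
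Assume now that $I$ has at least three distinct entries. Write $I=(a^{[s]},b^{[t]},Q)$, where $a>b$ are the two
largest ones, and where $Q$ consists of $j$ entries $<b$. Taking first $J=b^{[t]}$ and $P=a^{[s]}$, then $J=a^{[s]}$
and $P=a^{[t]}$ in (\ref{rho}), we find:
$$
\begin{array}{rcl}
\rho(I)\,\rho(b^{[d]})&\leq&4^{d^2}\rho(a^{[s]},b^{[t+j]})\,\rho(b^{[s+t]},Q)\\[1mm]
\rho(a^{[s+t]},Q)\,\rho(a^{[s]},b^{[t+j]})&\leq&4^{d^2}\rho(a^{[s+t]},b^{[j]})\,\rho(I)
\end{array}
$$
Apart from $I$, every family occurring here has fewer distinct entries than $I$. So the first line bounds $\rho(I)$
from above, and the second bounds it from below.
\qed
By (\ref{siu}), the proposition remains true if the $d$ copies of $H$ are replaced by $d$ fixed big classes. The
upper bound remains true for $d$ fixed nef classes. The constants then depend on these classes.

\section{The linear forms $c_p$}

We now attach to each index $p\in\{1,\dots,d\}$ a linear form $c_p$ on nef classes. Let $A$ be a nef class and $B$ a
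big class. Let $U$ be a list of $p-1$ big classes, and $W$ a list of $d-p$ big classes. We identify a list with the
product of its entries, and denote by $U_{2n}$ the pull-back of $U$ by $f^{2n}$. Set:
$$
R^p_n(A,B;U,W)=\frac{(U_{2n}\cdot A_n\cdot W)}{(U_{2n}\cdot B_n\cdot W)}
$$
When a single class stands in the place of $U$ or $W$, it is repeated the required number of times. The first lemma
shows that the choice of $U$ and $W$ hardly matters.

\begin{lem} \label{exchange}
Let $\theta=\max_i\sqrt{\mu_{i+1}/\mu_i}<1$. For fixed $A,B$ and fixed lists $U,W,U',W'$, we have:
$$
\sqrt{R^p_n(A,B;U,W)}-\sqrt{R^p_n(A,B;U',W')}=O(\theta^n)
$$
\end{lem}
\dem We may assume that $(U,W)$ and $(U',W')$ differ in only one entry. Write $U_{2n}\cdot W=u\cdot\Gamma$ and
$U'_{2n}\cdot W'=u'\cdot\Gamma$, where $\Gamma$ is the product of the $d-2$ common factors. Apply Lemma
\ref{ptolemy} to $A_n,B_n,u,u'$, and divide by $\sqrt{\pa{u}{B_n}\pa{u'}{B_n}}$. This gives:
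$$
\left|\sqrt{\frac{\pa{u}{A_n}}{\pa{u}{B_n}}}-\sqrt{\frac{\pa{u'}{A_n}}{\pa{u'}{B_n}}}\right|^2\leq
\frac{\pa{u}{u'}\pa{A_n}{B_n}}{\pa{u}{B_n}\pa{u'}{B_n}}
$$
We estimate the right side with Proposition \ref{mixed}. Its denominator is $\asymp(\lambda_{p-1}\lambda_p)^{2n}$.
If the modified entry belongs to $U$, then:
$$
\pa{u}{u'}=O(\lambda_p^{2n}) \quad\mbox{and}\quad \pa{A_n}{B_n}=O(\lambda_{p-2}^n\lambda_p^n)
$$
and the quotient is $O((\mu_p/\mu_{p-1})^n)$. If the modified entry belongs to $W$, then:
$$
\pa{u}{u'}=O(\lambda_{p-1}^{2n}) \quad\mbox{and}\quad \pa{A_n}{B_n}=O(\lambda_{p-1}^n\lambda_{p+1}^n)
$$
and the quotient is $O((\mu_{p+1}/\mu_p)^n)$.
\qed

\begin{lem} \label{limit}
For every nef class $A$, the limit $c_p(A)=\lim_n R^p_n(A,H;H,H)$ exists. The map $c_p$ is additive, homogeneous and
nondecreasing, it is positive on big classes, and $c_p(H)=1$. Moreover, for all $A,B,U,W$ as above:
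$$
\lim_{n\to\infty}R^p_n(A,B;U,W)=\frac{c_p(A)}{c_p(B)}
$$
\end{lem}
\dem We have the two identities:
$$
R^p_{n+1}(A,H;H,H)=R^p_n(A_1,H_1;H_2,H), \qquad R^p_n(A,H;H,H)=R^p_n(A_1,H_1;H_1,H_1)
$$
The first is a rewriting, and the second is obtained by pulling back every factor by $f$. By Lemma \ref{exchange},
the square roots of the two right sides differ by $O(\theta^n)$. So $\sqrt{R^p_n(A,H;H,H)}$ is a Cauchy sequence.
Each map $A\mapsto R^p_n(A,H;H,H)$ is additive, homogeneous, nondecreasing and equal to 1 on $H$, hence so is $c_p$.
A big class dominates a positive multiple of $H$, so $c_p$ is positive on it. The last assertion is clear when all
entries of $U$ and $W$ equal $H$, and Lemma \ref{exchange} gives the general case.
\qed

\begin{prop} \label{character}
For $g\in S(f)$, set $\chi_p(g)=c_p(g^*H)>0$. Then for every nef class $A$:
$$
c_p(g^*A)=\chi_p(g)\,c_p(A)
$$
The map $\chi_p$ is multiplicative, and $\chi_p(f)=\mu_p$.
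\end{prop}
\dem Assume that $g$ commutes with $f^m$, and let $n$ be a multiple of $m$. Then $g^*$ commutes with $(f^n)^*$ and
$(f^{2n})^*$. Pulling back every factor by $g$, we obtain:
$$
R^p_n(g^*A,g^*H;g^*H,g^*H)=R^p_n(A,H;H,H)
$$
The class $g^*H$ is big. By Lemma \ref{limit}, the limit of this equality is $c_p(g^*A)/c_p(g^*H)=c_p(A)$. For
$g,h\in S(f)$, it follows that $\chi_p(g\circ h)=c_p(h^*g^*H)=\chi_p(h)\chi_p(g)$.

Finally, Proposition \ref{mixed} gives $R^p_n(H_j,H;H,H)\asymp\mu_p^j$, uniformly in $n\geq j\geq0$. Thus
$\chi_p(f)^j=c_p(H_j)\asymp\mu_p^j$, which forces $\chi_p(f)=\mu_p$.
\qed

\begin{prop} \label{control}
There exists a constant $C>0$, depending only on $f$ and $H$, such that for every nef class $A$:
$$
C^{-1}\max_p c_p(A)\leq(A\cdot H^{d-1})\leq C\max_p c_p(A)
$$
\end{prop}
\dem For the first inequality, apply $c_p$ to (\ref{siu}) with $B=H$. For the second one, fix $n$ and write
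$u=H_{2n}$, $b=H_n$, $w=H$ and $a=A_n$. For $i,j\geq0$ with $i+j\leq d-1$, set:
$$
r(i,j)=\frac{(a\cdot u^i\cdot w^j\cdot b^{d-1-i-j})}{(u^i\cdot w^j\cdot b^{d-i-j})}
$$
Then $r(0,0)=(A\cdot H^{d-1})/(H^d)$ and $r(p-1,d-p)=R^p_n(A,H;H,H)$. Assume that $i+j\leq d-2$, and take
$\Gamma=u^i\cdot w^j\cdot b^{d-2-i-j}$. We have:
$$
r(i,j)=\frac{\pa{a}{b}}{\pa{b}{b}},\qquad r(i+1,j)=\frac{\pa{a}{u}}{\pa{b}{u}},\qquad
r(i,j+1)=\frac{\pa{a}{w}}{\pa{b}{w}}
$$
Lemma \ref{ptolemy} implies that $\pa{a}{b}\pa{u}{w}\leq2\pa{a}{u}\pa{b}{w}+2\pa{a}{w}\pa{b}{u}$. After dividing by
$\pa{u}{w}\pa{b}{b}$, this becomes:
$$
r(i,j)\leq 2\,\frac{\pa{b}{u}\pa{b}{w}}{\pa{u}{w}\pa{b}{b}}\,\big(r(i+1,j)+r(i,j+1)\big)
$$
The fraction on the right does not involve $A$. If each of its four terms is replaced by the corresponding value of
$M$, then it becomes 1, by (\ref{model}) with $P=(2n)$ and $Q=(0)$. So Proposition \ref{mixed} bounds this fraction
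by a constant $\kappa$ independent of $n,i,j$. After $d-1$ steps, we reach:
$$
\frac{(A\cdot H^{d-1})}{(H^d)}\leq(4\kappa)^{d-1}\max_p R^p_n(A,H;H,H)
$$
It remains to let $n$ tend to infinity.
\qed

\section{Proof of the main theorem}

The first assertion of Theorem \ref{main} will follow at once from the previous section. For the second one, we have
to show that the $\chi_p$ take a discrete set of values on $Z_\infty(f)$. This rests on two standard properties of
maps of bounded degree, which we establish first.

Embed $X$ in $\PP^s$ by means of $H$, with homogeneous coordinates $x_0,\dots,x_s$. Set $K=k(X)$ and
$\xi_j=x_j/x_0$. For $e\geq1$, we view $V_e=H^0(X,eH)$ as a subspace of $K$, by dividing sections by $x_0^e$. Let
$\BB_e$ be the set of dominant rational self-maps $g$ of $X$ such that:
$$
g^*\xi_j=P_j/Q_j \quad\mbox{with}\quad P_j,Q_j\in V_e,\; Q_j\neq0 \qquad (1\leq j\leq s)
$$
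We then say that the point $(P_j,Q_j)_j$ of $V_e^{2s}$ {\em represents} $g$.

\begin{lem} \label{bounded}
If $\deg(g)\leq e$, then $g\in\BB_e$. Conversely, if $g\in\BB_e$, then $\deg(g)\leq se(H^d)$.
\end{lem}
\dem On a model where $g$ becomes a morphism, pull back the divisor $x_0=0$, and let $D$ be its direct image on $X$.
Then $D$ is an effective Weil divisor of degree $\deg(g)$, and $\mathrm{div}(g^*\xi_j)+D\geq0$. A subvariety of
degree $t$ of $\PP^s$ is a set-theoretic intersection of hypersurfaces of degree at most $t$. We apply this to the
components of $D$, choosing hypersurfaces that do not contain $X$. If $\deg(g)\leq e$, we find a nonzero section $Q$
of $eH$ whose divisor is $\geq D$. Since $X$ is normal, each $Q\cdot g^*\xi_j$ is a section of $eH$. So $g\in\BB_e$.

Conversely, after reduction to the common denominator $Q_1\cdots Q_s$, a map $g\in\BB_e$ is given by sections of
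$seH$. Hence $g^*H\leq seH$.
\qed
Given elements $a_1,\dots,a_l,b_1,\dots,b_l$ of $K$, consider the set:
$$
E(a,b)=\{g\in\Bir(X)\;|\;a_1g^*b_1,\dots,a_lg^*b_l \mbox{ are linearly dependent over } k\}
$$
We endow $\Bir(X)$ with the coarsest topology for which all these sets are closed.

\begin{lem} \label{noether}
Left translations are homeomorphisms of $\Bir(X)$. For every $e$, the subspace $\BB_e\cap\Bir(X)$ is closed and
noetherian.
\end{lem}
\dem The inverse image of $E(a,b)$ by $g\mapsto h\circ g$ is $E(a,h^*b)$, which proves the first assertion. Let
$v_1,\dots,v_t$ be a basis of $V_e$. A map $g$ lies in $\BB_e$ if and only if, for every $j$, the functions
$v_1,\dots,v_t,v_1g^*\xi_j,\dots,v_tg^*\xi_j$ are linearly dependent. So $\BB_e\cap\Bir(X)$ is closed.

Let $\Omega\subset V_e^{2s}$ be the set of points that represent a birational map. It is noetherian for the topology
induced by the Zariski topology. So it is enough to show that the surjection $\Omega\to\BB_e\cap\Bir(X)$ is
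continuous. Write $b_i=F_i(\xi)/F_0(\xi)$, where $F_0,\dots,F_l$ are polynomials of degree at most $\nu$ and
$F_0(\xi)\neq0$. A point of $\Omega$ is sent into $E(a,b)$ if and only if the functions:
$$
a_i\,(Q_1\cdots Q_s)^{\nu}\,F_i(P_1/Q_1,\dots,P_s/Q_s)\qquad(1\leq i\leq l)
$$
are linearly dependent. These functions lie in a fixed finite-dimensional subspace of $K$, and depend polynomially on
$(P_j,Q_j)_j$. So the condition is Zariski closed.
\qed

\subsection{The degree estimate}

Let $g$ be an element of $S(f)$. Proposition \ref{control}, applied to $A=g^*H$, gives:
\begin{equation} \label{estimate}
C^{-1}\max_p\chi_p(g)\leq\deg(g)\leq C\max_p\chi_p(g)
\end{equation}
By Proposition \ref{character}, we have $\chi_p(g^n)=\chi_p(g)^n$. Applying (\ref{estimate}) to $g^n$ and taking
$n$-th roots, we find $\lambda_1(g)=\max_p\chi_p(g)$. This proves the first assertion of Theorem \ref{main}.

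\subsection{The structure of $Z_\infty(f)$}

Consider the morphism of groups:
$$
\ell:Z_\infty(f)\longrightarrow\RR^d,\quad g\longmapsto(\log\chi_1(g),\dots,\log\chi_d(g))
$$
First we check that its kernel is $N$. If $\ell(g)=0$, then $\lambda_1(g)=1$. Conversely, assume that
$\lambda_1(g)=1$. By log-concavity, $\lambda_1(g^{-1})=\lambda_{d-1}(g)\leq\lambda_1(g)^{d-1}=1$. So all coordinates
of both $\ell(g)$ and $-\ell(g)$ are $\leq0$, and $\ell(g)=0$. In particular $N$ is a normal subgroup. By
(\ref{estimate}), its elements have degree at most $C$.

Next we show that the image of $\ell$ is discrete. For $0<\epsilon\leq1$, set:
$$
G_\epsilon=\{g\in Z_\infty(f)\;|\;\|\ell(g)\|<\epsilon\}
$$
By (\ref{estimate}) and Lemma \ref{bounded}, all these sets lie in a single $\BB_e$. By Lemma \ref{noether}, their
closures also lie in $\BB_e$, and do not depend on $\epsilon$ when $\epsilon$ is small. Choose $\epsilon\leq1/2$ such
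that $G_\epsilon$ and $G_{2\epsilon}$ have the same closure $F$, and let $g\in G_\epsilon$. Since
$gG_\epsilon\subset G_{2\epsilon}$ and left translations are continuous, we have $gF\subset F$. But $F$ contains the
identity, so it contains $g^n$ for every $n\geq0$. By Lemma \ref{bounded}, the sequence $\deg(g^n)$ is bounded. Thus
$g\in N$ and $\ell(g)=0$.

The image of $\ell$ is therefore a discrete subgroup of $\RR^d$, hence free of some rank $r\leq d$. If $r$ were equal
to $d$, it would contain a vector $\ell(g)$ with all coordinates negative. This would give $\lambda_1(g)<1$, which is
impossible since degrees are positive integers. So $r\leq d-1$, and Theorem \ref{main} is proved.

\section{Proof of Corollary \ref{hyperbolic}}

Assume that $f$ is cohomologically hyperbolic, and that infinitely many maps $g$ of degree at most $e$ commute with
$f$. We first build an $f$-invariant linear form out of these maps, and then show that no such form exists.

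By Lemma \ref{bounded}, each of these maps is represented by a point $t_g$ of $V_e^{2s}$. The Zariski closure of the
set of points $t_g$ has an irreducible component $T$ of dimension $\tau\geq1$, in which the points $t_g\in T$ are
dense. The functions $P_j/Q_j$ define a rational map $\Phi$ from $T\times X$ to $\PP^s$, whose restriction to
$\{t_g\}\times X$ is $g$. By density, $\Phi$ maps $T\times X$ dominantly to $X$, and:
\begin{equation} \label{family}
f\circ\Phi=\Phi\circ(\mathrm{Id}\times f)
\end{equation}
Let $Y$ be a normal projective variety birational to $T$, and let $L$ be an ample divisor on $Y$. The generic fibre of
the projection $Y\times X\to X$ is the normal projective $K$-variety $Y_K$. For a nef class $A$, restrict $\Phi^*A$ to
a model of $Y_K$ and set:
$$
\alpha(A)=(\Phi^*A\cdot L^{\tau-1})_{Y_K}
$$
The map $\alpha$ is additive, homogeneous and nondecreasing. By (\ref{family}), the class $\Phi^*f^*A$ is obtained
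from $\Phi^*A$ by the extension of scalars $f^*:K\to K$. This operation preserves intersection numbers, so
$\alpha(f^*A)=\alpha(A)$. Moreover $\alpha(H)>0$. Otherwise the functions $\Phi^*\xi_j$ would have no pole on $Y_K$.
They would then belong to $K$, and all the maps $g$ with $t_g\in T$ would coincide.

Since no $\mu_p$ equals 1, there is an index $q$ such that $\lambda_q>\lambda_i$ for all $i\neq q$. Set $B=H_{2n}+H$.
By Proposition \ref{mixed}, we have:
$$
(B^d)\asymp\lambda_q^{2n}\quad\mbox{and}\quad(H_n\cdot B^{d-1})\asymp\max_{0\leq i<d}(\lambda_i\lambda_{i+1})^n
$$
So (\ref{siu}) gives $H_n\leq\epsilon_n(H_{2n}+H)$, where $\epsilon_n$ tends to zero. This is a recursive inequality of
the kind introduced in \cite{Xi}. Applying $\alpha$, we get $\alpha(H)\leq2\epsilon_n\alpha(H)$ for all $n$, which is
absurd. This proves the first assertion.

In particular $N\cap Z(f)$ is finite. By Theorem \ref{main}, the quotient of $Z(f)$ by this subgroup is free abelian of
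rank at most $d-1$. So $Z(f)$ is finitely generated and has a finite commutator subgroup. The centre of such a group has
finite index, and the second assertion follows.

\section{Proof of Corollary \ref{primitive}}

Here $k=\CC$ and $f$ is birational and primitive. Note that $\lambda_1=\mu_1>1$, since $\mu_1\cdots\mu_d=1$. So $f$
does not belong to $N$, and $r\geq1$. If $N$ is finite, then as above $Z_\infty(f)$ is finitely generated and contains
$\ZZ^r$ with finite index. A single iterate of $f$ commutes with all generators, and we are in the first case.

Assume now that $N$ is infinite. We use Weil's regularization theorem (see \cite{We} and \cite{Ca2}): a subgroup of
$\Bir(X)$ of bounded degree acts by automorphisms on some smooth projective variety $Y$ birational to $X$, and meets
only finitely many components of $\Aut(Y)$. The Zariski closure $G$ of $N$ in $\Aut(Y)$ is thus an algebraic group of
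positive dimension. For $g\in Z_\infty(f)$, consider the set:
$$
\{(a,b)\in G\times G\;|\;g\circ a=b\circ g\}
$$
It is the stabilizer of the graph of $g$, hence a closed subgroup of $G\times G$. Its two projections to $G$ are
injective. Their images are closed and contain $N$, because $g$ normalizes $N$. So both projections are isomorphisms,
and conjugation by $g$ is an automorphism $\sigma_g$ of the algebraic group $G$.

Among the nontrivial closed connected subgroups of $G$ that are stable under all automorphisms of $G$, choose one,
say $G'$, of minimal dimension. Each closed connected characteristic subgroup of $G'$ is trivial or equal to $G'$. We
apply this to its largest connected linear subgroup, its radical, its derived subgroup and its unipotent radical. We
find that $G'$ is an abelian variety, a torus, a vector group or a semisimple group. The field $\CC(Y)^{G'}$ is stable
under $f^*$ and has transcendence degree $<d$. Since $f$ is primitive, it is equal to $\CC$. By Rosenlicht's theorem
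(see \cite{Ro}), $G'$ has an open orbit, which we identify with a quotient $G'/G''$. \\ \\
\underline{First case}: $G'$ is semisimple. \\ \\
The outer automorphism group of $G'$ is finite. So $f^m=a\circ h$ for some $m\geq1$, where $a\in G'$ and $h$ commutes
with $G'$. Being equivariant, $h$ is regular on $G'/G''$, and has the form $xG''\mapsto xuG''$ for some $u$ in the
normalizer of $G''$. Thus $f^m$ belongs to an algebraic group acting on $G'/G''$. Its iterates have bounded degree,
which contradicts $\lambda_1>1$. \\ \\
\underline{Second case}: $G'$ is commutative. \\ \\
Since the action is faithful, $G''$ is trivial and $X$ is birational to $G'$. Every $g\in Z_\infty(f)$ satisfies
$g(ax)=\sigma_g(a)g(x)$, so $g$ is the automorphism $\sigma_g$ followed by a translation. If $G'$ were a vector group,
then $f$ would be an affine map of $\CC^d$, and we would have $\lambda_1=1$. Hence $G'$ is a torus or an abelian variety.

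\section{An application of Corollary \ref{hyperbolic}}

We end with a family of automorphisms of $k^3$, viewed as birational maps of $\PP^3$. For integers $a,b\geq1$, set:
$$
f:k^3\longrightarrow k^3,\quad(x,y,z)\longmapsto(y,\;z,\;x+y^az^b)
$$
We claim that $f$ always has simple spectrum. If $a\neq b$, we claim moreover that every dominant rational map
commuting with an iterate of $f$ is polynomial, and that the centralizer of $f$ in $\Bir(\PP^3)$ contains $\ZZ$ or
$\ZZ^2$ with finite index.

We have $f^n=(x_n,x_{n+1},x_{n+2})$, where $x_{n+3}=x_n+x_{n+1}^ax_{n+2}^b$. By induction, the degrees $e_n$ of the
polynomials $x_n$ are nondecreasing and satisfy $e_{n+3}=ae_{n+1}+be_{n+2}$, because this number exceeds $e_n$. The
same computation holds for $f^{-1}$, with $a$ and $b$ exchanged. Since $\lambda_2=\lambda_1(f^{-1})$, the numbers
$\lambda_1,\lambda_2>1$ are determined by:
$$
\lambda_1^2=b\lambda_1+a\quad\mbox{and}\quad\lambda_2^2=a\lambda_2+b
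$$
These relations give $\lambda_i<a+b<\lambda_j^2$ for all $i,j\in\{1,2\}$. So $f$ has simple spectrum. If
$\lambda_1=\lambda_2$, then $(b-a)(\lambda_1-1)=0$. Hence $f$ is cohomologically hyperbolic when $a\neq b$, and the
assertion on its centralizer follows from Corollary \ref{hyperbolic}.

Still assuming $a\neq b$, we check that no irreducible surface of $k^3$ is periodic. An equation $P$ of such a surface
would satisfy $P\circ f^m=cP$ for some $m\geq1$ and $c\in k^*$. Let $A$ be the pull-back of the class of a point by
$P:\PP^3\dashrightarrow\PP^1$. Then $A$ is a nef class with $(A\cdot H^2)>0$ and $(f^m)^*A=A$. By Proposition
\ref{character}, we have $(\mu_p^m-1)c_p(A)=0$. So $c_p(A)=0$ for every $p$, which contradicts Proposition
\ref{control}.

Finally, let $g$ be a dominant rational map that commutes with $f^m$. The algebra $g^*k[x,y,z]$ is finitely generated,
and $(f^m)^*$ maps it onto itself. The irreducible surfaces of $k^3$ along which one of its elements has a pole thus
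form a finite set, which is permuted by $f^m$. This set must be empty, and $g$ is polynomial.

\end{document}
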